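\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dis}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Data Assimilation For The Wave Equation On Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
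We prove that the geometric control condition implies observability of the wave equation on every Lipschitz polyhedron in $\R^3$, convex or not, in the time given by the condition. Only the geometric rays have to meet the observation set. The rays diffracted by edges and vertices can be disregarded, although they can carry a fixed fraction of the energy at arbitrarily high frequency. The proof shows that the support of any limit of high frequency energy densities contains a complete geometric ray. As a consequence, a stabilized finite element method for data assimilation converges linearly on convex polyhedra, under a condition that involves only the domain, the observation set and the observation time.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a polyhedron, that is, a bounded, connected Lipschitz domain whose boundary is a finite union of planar polygons. Let $T>0$, write $\M=(0,T)\times\Omega$, and let $u$ solve
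\begin{equation}\label{pf}
\begin{cases}
\Box u:=\p_t^2u-\Delta u=f&\text{in }\M,\\
u=0&\text{on }(0,T)\times\p\Omega,\\
u|_{t=0}=u_0,\quad \p_tu|_{t=0}=u_1&\text{in }\Omega.
\end{cases}
\end{equation}
The wave is measured on $\cO=(0,T)\times\omega$, where $\omega\subset\overline\Omega$ is relatively open, and we study the following data assimilation problem.

\medskip
\noindent (DA) Recover $u_0$ and $u_1$ from $f$ and $u|_\cO$.
\medskip

\noindent This problem is Lipschitz stable precisely when the solutions with $f=0$ satisfy
\begin{equation}\label{obs}
\|u_0\|_{L^2(\Omega)}+\|u_1\|_{H^{-1}(\Omega)}\leq C\|u\|_{L^2(\cO)}.
\end{equation}

On a smooth domain, \eqref{obs} follows from the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR}. Finite element methods are most naturally posed on polyhedra, where that theorem does not apply. For this reason Burman, Feizmohammadi and Oksanen \cite[Section 5.2]{BFO} assume, in the polyhedral case, that $\Omega$ is exhausted by smooth domains with uniformly bounded observability constants. They ask for a condition formulated in terms of $\Omega$, $\omega$ and $T$ alone.

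Our main result, Theorem \ref{thm:obs}, gives such a condition on every polyhedron: \emph{the estimate \eqref{obs} holds if every geometric ray meets $\omega$ at some time in $(0,T)$.} A geometric ray is reflected by the faces in the usual way. When it hits an edge, it has at most two continuations, namely the limits of the billiard trajectories that miss the edge on either side. At a vertex the same rule is applied on the spherical polygon of directions.

Waves do not in general follow these rays. A wave that hits an edge spreads over a whole cone of directions, and a wave that hits a vertex spreads in all directions. If the incoming wave is focused on the edge or the vertex, then the diffracted wave is as strong as the incoming one. Hence the set that carries the energy at high frequency is not a union of geometric rays. We prove that it always \emph{contains} one, which is enough for \eqref{obs}. In particular, diffracted rays may avoid $\omega$ forever without destroying stability. Section \ref{sec:example} gives an example.

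The proof has three ingredients. First, a passage through an edge or a vertex is described by a half wave propagator, at time $\pi$, on the cross section. This propagator satisfies an uncertainty principle: the supports of a function and of its image always contain two geometrically related points. Second, high frequency waves on the cross section at a vertex generate exact Euclidean waves that stay away from the vertex. This reduces the vertices to the edges. Third, in three dimensions, energy that has been focused once cannot be focused again.

The converse of the theorem holds for the geometric rays that are limits of ordinary billiard trajectories. A ray that meets the edges several times can fail to be such a limit, and we do not decide whether these rays need to be controlled. See Section \ref{sec:nec}.

\subsection{Previous literature}

The numerical analysis of (DA) rests on \eqref{obs}. This is the case for the mixed methods of \cite{CM}, the stabilized methods of \cite{BFO,BFMO,BP}, and the least squares method of \cite{DMS}.

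For smooth boundaries, the relation between \eqref{obs} and the geometric control condition was established in \cite{BLR,BG,LLTT}. The smoothness was lowered to $C^3$ in \cite{Burq} and to $C^2$ in \cite{BDL}. On polygons and polyhedra, observability has been proved by multipliers, starting with Grisvard \cite{Gr}; see also \cite{CL} for simplices. The multiplier method requires observation on or near a large part of the boundary, as in the $\Gamma$-condition recalled in \cite{BFO}.

A second line of work concerns diffraction, following Keller \cite{K}. Cheeger and Taylor \cite{CT} computed the wave propagator on cones, and the role of the time $\pi$ on the cross section goes back to them. Lebeau \cite{Le} and Vasy \cite{V} proved propagation of singularities on manifolds with corners. Their theorems allow all the diffracted rays, so a control condition derived from them has to involve all these rays. Melrose and Wunsch \cite{MW}, and Melrose, Vasy and Wunsch \cite{MVW}, showed that the diffracted wave is smoother than the geometric one under a nonfocusing hypothesis. Our geometric rays are modelled on theirs. The closest result in spirit that we know of is due to Baskin and Wunsch \cite{BW}. They obtain nontrapping resolvent estimates in the presence of isolated cone points, when only diffracted rays are trapped, under assumptions on the position of these points. The estimate \eqref{obs} concerns all solutions on a fixed time interval, so we cannot assume nonfocusing, and we have to treat edges that meet at vertices.

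We use the defect measures of G\'erard and Tartar \cite{G,Ta}. Splitting a sequence according to whether a conserved momentum stays bounded is the idea of second microlocalization, see for instance \cite{AM}. The homogeneous solutions in Section \ref{sec:vertices} are a variant of the conical solutions in \cite{KB}. Lemma \ref{lem:unc} adapts the compactness and uniqueness argument of \cite{BLR}.

\section{Continuum Estimates}

We begin by defining the rays. Let $X$ be the space obtained by gluing two copies of $\overline\Omega$ along $\p\Omega$, and let $\Sigma\subset X$ be the union of the closed edges. Then $X^\circ=X\setminus\Sigma$ is a flat manifold, and its geodesics project to billiard trajectories in $\overline\Omega$. Write $C(\cY)$ for the cone over $\cY$, with metric $dr^2+r^2d\theta^2$. Near a point of $\Sigma$, the space $X$ is isometric to one of two \emph{models}.
\begin{itemize}
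\item At an open edge with dihedral angle $\alpha$, the model is $\R_y\times C(\bS)$, where $\bS=\R/2\alpha\Z$.
\item At a vertex, the model is $C(Y)$, where $Y$ is the double of a spherical polygon. The surface $Y$ has one cone point for each edge at the vertex, and the complement of these points is connected.
\end{itemize}
We call $\cY=\bS$ or $\cY=Y$ the \emph{link}. All Laplacians are Friedrichs extensions, and the corresponding wave equations have unit speed of propagation. The odd extension of a Dirichlet wave on $\Omega$ is a wave on $X$.

A \emph{leg} is a maximal unit speed geodesic $\gamma:(t_-,t_+)\to X^\circ$, or a unit speed curve that runs through an open edge from one end to the other. The parametrization by time is part of the data. If $t_+<\infty$, then the leg arrives at $\Sigma$ with a constant value of $\theta$. We describe its \emph{end} by $(z,\theta)$, where
\[
z=(t_+,y,\zeta),\quad \zeta=\dot y\in(-1,1),\quad\text{at an edge},\qquad\qquad z=t_+\quad\text{at a vertex}.
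\]
The \emph{beginning} of a leg is described in the same way. Either one determines the leg.

A pair $(\theta_-,\theta_+)\in\bS\times\bS$ is \emph{geometric} if $\theta_+=\theta_-\pm\pi$. A \emph{geometric arc} in $Y$ is a unit speed curve that is a geodesic away from the cone points, and whose directions of arrival and departure at each cone point form a geometric pair. A pair in $Y\times Y$ is \emph{geometric} if it is joined by a geometric arc of length $\pi$. In both cases $\cR\subset\cY\times\cY$ denotes the set of geometric pairs.

If one leg ends at $(z,\theta_-)$, another begins at $(z,\theta_+)$, and $(\theta_-,\theta_+)\in\cR$, then we call the second a \emph{successor} of the first. A \emph{geometric ray} is a locally finite concatenation of legs, each a successor of the previous one, or a restriction of such a curve. It is \emph{complete} if it is defined on $\R$. The same definitions apply in the models. Notice that a diffracted ray would be allowed to use any pair $(\theta_-,\theta_+)$.

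\begin{defn}\label{def:gcc}
The set $\cO=(0,T)\times\omega$ satisfies the geometric control condition if, for every complete geometric ray $\gamma$, there is $t\in(0,T)$ such that the projection of $\gamma(t)$ to $\overline\Omega$ lies in $\omega$.
\end{defn}

The estimate needed in the analysis of finite element methods is the following.

\begin{thm}\label{thm:stab}
Let $\Omega\subset\R^3$ be a polyhedron and let $\cO$ satisfy the geometric control condition. Then all $e\in H^1(\M)$ that vanish on $(0,T)\times\p\Omega$ satisfy
\[
\sup_{t\in[0,T]}\|e(t)\|_{L^2(\Omega)}\lesssim\|e\|_{L^2(\cO)}+\|\Box e\|_{H^{-1}(\M)}.
\]
\end{thm}

It follows from our main theorem.

\begin{thm}[Observability estimate]\label{thm:obs}
Let $\Omega\subset\R^3$ be a polyhedron and let $\cO$ satisfy the geometric control condition. Then there is $C>0$ such that \eqref{obs} holds for all solutions of \eqref{pf} with $f=0$ and $(u_0,u_1)\in L^2(\Omega)\times H^{-1}(\Omega)$.
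\end{thm}

This theorem in turn rests on a statement about high frequency waves, which is proved in Sections \ref{sec:transport} and \ref{sec:rays}.

\begin{thm}\label{thm:ray}
Let $v_j$ be solutions of the wave equation on $\R\times X$ with bounded energy. Suppose that $v_j\to0$ in $L^2_{\rm loc}$ and that $|\p_tv_j|^2\,dt\,dx$ converges weakly to a measure $m\neq0$. Then $\supp m$ contains the graph of a complete geometric ray.
\end{thm}

In the rest of this section we derive the first two theorems from the third. We need some elementary properties of the rays.

\begin{lem}\label{lem:geom}
\begin{enumerate}
\item[(i)] Locally uniform limits of geometric rays are geometric rays, and likewise for geometric arcs. In particular, $\cR$ is closed.
\item[(ii)] A chain of legs, each a successor of the previous one, has finitely many junctions in any bounded time interval.
\item[(iii)] A geometric ray in $C(Y)$ that misses the vertex projects radially to a geometric arc. This arc has length $\pi$ if the ray is complete.
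\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathbb H$ be the closed half plane, with polar coordinates $r\geq0$, $0\leq\varphi\leq\pi$. In the edge model, the geometric rays are the images of unit speed straight segments in $\R\times\mathbb H$ under the maps $(y,r,\varphi)\mapsto(y,r,\theta_0+\varphi)$. Indeed, a segment that crosses the axis lies in the boundary plane, and so it produces a jump $\pm\pi$ in $\theta$. This family is closed under limits, and its members have at most one junction. The same description holds near a cone point of $Y$, with a spherical half disc in place of $\R\times\mathbb H$. Thus geometric arcs are closed under limits, and the length between two junctions of an arc is bounded below.

In $C(Y)$, a leg that is not radial projects to a great circle arc. At an edge, $\dot r=\zeta$ is continuous, and the angular coordinates of the two legs are the directions of the two projected arcs at the cone point. Hence the geometric rays in $C(Y)$ are the images of unit speed straight segments in $\mathbb H$ under the maps $(r,\varphi)\mapsto(r,c(\varphi))$, where $c:[0,\pi]\to Y$ is a geometric arc. Segments through the origin give the junctions at the vertex. Since the set of such $c$ is compact, (i) and (iii) follow. The two descriptions also show that junctions cannot accumulate at any point of $\Sigma$, which is (ii).
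\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
Write $u=\p_tv$, where $v$ is a Dirichlet wave whose energy $E(v)$ is equivalent to the square of the left-hand side of \eqref{obs}. By Lemma \ref{lem:geom} and the Arzel\`a--Ascoli theorem, there is $\varepsilon>0$ such that every complete geometric ray meets $\cO'=(\varepsilon,T-\varepsilon)\times\omega$. We claim that
\begin{equation}\label{weakobs}
E(v)\lesssim\|\p_tv\|^2_{L^2(\cO')}+\|v\|^2_{L^2(\M)}.
\end{equation}
Otherwise there are $v_j$ with $E(v_j)=1$ for which the right-hand side tends to zero. Their Cauchy data tend to zero weakly, so their odd extensions tend to zero in $L^2_{\rm loc}(\R\times X)$. Along a subsequence, $|\p_tv_j|^2\,dt\,dx$ converges weakly to a measure $m$, and $m\neq0$ by equipartition of energy. The support of $m$ misses the preimage of $\cO'$, which contradicts Theorem \ref{thm:ray}.

By \eqref{weakobs}, the waves with $\p_tv=0$ on $\cO'$ form a finite dimensional space. If $\p_tv=0$ on $\cO$, then this space contains the translates $v(\cdot+s)$, $|s|<\varepsilon$. Hence $v$ is a finite sum of eigenmodes. It is then analytic in $\R\times\Omega$, and so $\p_tv=0$ and $v=0$. The usual compactness argument now removes the last term of \eqref{weakobs}, once $\cO'$ is replaced by $\cO$.
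\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Write $\Box e=\p_tf_0+f_1$, where the norms of $f_0\in L^2(\M)$ and $f_1\in L^2(0,T;H^{-1}(\Omega))$ are bounded by $C\|\Box e\|_{H^{-1}(\M)}$. With $A=(-\Delta)^{1/2}$, put
\[
w(t)=\int_0^t\Big(\cos((t-s)A)f_0(s)+A^{-1}\sin((t-s)A)f_1(s)\Big)\,ds.
\]
Then $\sup_t\|w(t)\|_{L^2(\Omega)}\lesssim\|\Box e\|_{H^{-1}(\M)}$. Expansion in eigenfunctions shows that $e-w$ is a homogeneous Dirichlet wave with data in $L^2\times H^{-1}$. It remains to apply Theorem \ref{thm:obs} to $e-w$.
\end{proof}

\section{Transport of Energy}\label{sec:transport}

The proof of Theorem \ref{thm:ray} will use auxiliary waves on the models, with values in a separable Hilbert space $\cH$. Let $\cU$ be an open subset of $\R\times X$, or of the product of $\R$ with a model. A \emph{wave sequence} in $\cU$ is a sequence of $\cH$-valued weak solutions $v_j$ such that $v_j\to0$ in $L^2_{\rm loc}$, and $\nabla_{t,x}v_j$ is bounded in $L^\infty_tL^2_x$ on compact sets. We write $u_j=\p_tv_j$, and denote by $m$ the weak limit of $|u_j|^2\,dt\,dx$. From now on we pass to subsequences without comment.

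Away from $\Sigma$, the sequence $u_j$ has a defect measure \cite{G,Ta}, which gives the limits of $\langle Bu_j,u_j\rangle$ for scalar pseudodifferential operators $B$ of order zero. It is carried by $|\xi|=|\tau|$, and its image under the passage to the velocity $-\xi/\tau$ is invariant under the geodesic flow. The usual proofs apply to $\cH$-valued functions, because $u_j\to0$ strongly in $H^{-1}_{\rm loc}$.

We also use the tangential version of this measure. Let $G_j(t,y,p)$ be bounded in $L^2$, where $p$ is a further variable, and suppose that its frequency in $(t,y)$ tends to infinity. Its \emph{limit density} is the measure $\sigma$ in the variables $(t,y,\zeta,p)$ such that
\begin{equation}\label{density}
\big\|a(p)\,c(-D_y/D_t)\,b(t,y)\,G_j\big\|^2\to\int|a(p)\,b(t,y)\,c(\zeta)|^2\,d\sigma
\end{equation}
for all test functions $a,b,c$. At a vertex, $y$, $\zeta$ and $c$ are to be omitted. By the Cauchy--Schwarz inequality, adding a sequence whose measure vanishes on a Borel set does not change a defect measure, or a limit density, on that set.

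On the links we define
\[
\nu=|D_\theta|\quad\text{on }\bS,\qquad\qquad \nu=(-\Delta_Y+1/4)^{1/2}\quad\text{on }Y.
\]
As test functions on $Y$ we use the smooth functions that are constant near the cone points. They are dense in the continuous functions.

\begin{lem}\label{lem:comm}
Let $a$ be a test function on $\cY$. Then $[\nu,a]$ is bounded on $L^2(\cY)$. Consequently $\|[e^{is\nu},a]\|\lesssim|s|$, and $\|[g(\nu/\lambda),a]\|\lesssim\lambda^{-1}$ for $\lambda>0$ and $g$ in a bounded subset of $C_c^\infty(\R)$.
\end{lem}

\begin{proof}
On the circle the first claim is classical. On $Y$, the first order operator $[\nu^2,a]$ maps $D(\nu)$ to $L^2$. By duality and interpolation it maps $D(\nu^{1/2})$ to its dual. With $R_\lambda=(\nu^2+\lambda^2)^{-1}$ we have
\[
[\nu,a]=\frac2\pi\int_0^\infty\lambda^2R_\lambda[\nu^2,a]R_\lambda\,d\lambda,\qquad
\int_0^\infty\lambda^2\|\nu^{1/2}R_\lambda\phi\|^2\,d\lambda=\frac\pi4\|\phi\|^2,
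\]
and the Cauchy--Schwarz inequality gives the first claim. The other two follow from Duhamel's formula and Fourier inversion.
\end{proof}

\subsection{Decomposition into legs}

To study a wave sequence near a point over $\Sigma$, we cut off its Cauchy data and solve the wave equation on the model. By finite speed of propagation this changes nothing near the point. We obtain a wave sequence on the model that has bounded energy, and compact support for bounded times.

Let $(\tau,\eta)$ be dual to $(t,y)$, and put $\kappa=(\tau^2-\eta^2)^{1/2}$. At a vertex we set $\eta=0$. Define $U_j(r)=r^{1/2}u_j(\cdot,r,\cdot)$ at an edge and $U_j(r)=r\,u_j(\cdot,r,\cdot)$ at a vertex, so that the volume element for $U_j$ is $dy\,dr\,d\theta$. The Hankel transform diagonalizes the Laplacian on a cone \cite{CT}. Therefore the Fourier transform of $U_j(r)$ in $(t,y)$ has the form
\begin{equation}\label{hankel}
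\widehat U_j(r)=(2\pi|\tau|r)^{1/2}J_\nu(\kappa r)\widehat F_j.
\end{equation}
Here $F_j(t,y,\theta)$ is bounded in $L^2$, its Fourier transform is supported in $|\eta|\leq|\tau|$, and $1_{\{|\tau|\leq R\}}\widehat F_j\to0$ for every $R$.

We need two standard estimates for Bessel functions \cite{O}, both uniform in $\nu\geq0$:
\begin{align}
|J_\nu(x)|&\lesssim|x^2-\nu^2|^{-1/4},&&x>0,\label{bes1}\\
J_\nu(x)&=\frac{\sqrt{2/\pi}}{(x^2-\nu^2)^{1/4}}\cos\Big(x+\psi-\frac{\pi\nu}2-\frac\pi4\Big)+O(x^{-3/2}),&&x\geq\max(1,2\nu),\label{bes2}
\end{align}
where $\psi=\sqrt{x^2-\nu^2}-x+\nu\arcsin(\nu/x)$. Observe that $\psi=xh(\nu/x)$, with $h$ smooth and $h(s)=O(s^2)$. By \eqref{bes1} we have $\int_0^RJ_\nu(x)^2x\,dx\lesssim R\min(1,R/\nu)$. Hence, for each $(\tau,\eta)$ and each eigenspace of $\nu$,
\begin{equation}\label{smoothing}
\int_0^\rho|\widehat U_j(r)|^2\,dr\lesssim\rho\,\frac{|\tau|}{\kappa}\min\Big(1,\frac{\rho|\tau|}{\nu}\Big)|\widehat F_j|^2.
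\end{equation}

In the next statement, a leg in $\cU$ means a connected component of the part of a leg whose graph lies in $\cU$.

\begin{prop}\label{prop:legs}
For a wave sequence in $\cU$ there is a $\sigma$-finite measure $\Pi$ on the legs in $\cU$, determined by the defect measure and the limit densities at the edges, such that
\[
\int\varphi\,dm=\int\!\!\int\varphi(t,\gamma(t))\,dt\,d\Pi(\gamma),\qquad\varphi\in C_c(\cU).
\]
In particular, $\Pi$-almost every leg has its graph in $\supp m$.
\end{prop}

\begin{proof}
Away from $\Sigma$ this is the invariance of the defect measure under the geodesic flow. By \eqref{smoothing}, $m$ has no mass over a vertex.

In the edge model, let $\hat\mu$ be the limit density of $u_j$, with $p=(r,\theta)$. It is carried by $|\zeta|\leq1$, and for $r>0$ it is the image of the defect measure. By \eqref{smoothing}, its restriction to $r=0$ is carried by $\zeta=\pm1$. A pseudodifferential operator $B$ in $(t,y)$ of order $-1$, with compactly supported kernel, commutes with the Laplacian on $C(\bS)$. Therefore $\langle[\p_t^2-\p_y^2,B]u_j,u_j\rangle=0$. In the limit, the marginal of $\hat\mu$ in $(t,y,\zeta)$ is annihilated by $\p_t+\zeta\p_y$. The same is true for its restriction to $\zeta=\pm1$.

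The legs in $r>0$ with $\zeta=\pm1$ are lines parallel to the edge, so their contribution satisfies this equation too. Subtracting it, we see that $\hat\mu|_{r=0}$ is transported along the edge with unit speed. This defines $\Pi$ on the legs that run through the edges.
\end{proof}

\subsection{Passage through an edge or a vertex}

Fix an open edge or a vertex. Let $\sigma_-$ be the measure $\Pi$ on the legs that end there, and let $\sigma_+$ be the measure $\Pi$ on the legs that begin there. We regard both as measures in $(z,\theta)$.

\begin{prop}\label{prop:passage}
Locally in $(t,y)$, there is a bounded sequence $G_j(t,y,\theta)$ in $L^2$, with values in $\cH\oplus\cH$, such that $\sigma_-$ is the limit density of $G_j$ and $\sigma_+$ is the limit density of $e^{i\pi\nu}G_j$, on the set $|\zeta|<1$.
\end{prop}

\begin{proof}
We work on the model. Let $u_j^\pm$ be the parts of $u_j$ with $\pm\tau>0$. Replacing $u_j$ by $(u_j^+,\overline{u_j^-})$ does not change $\Pi$, so we may assume that $\widehat F_j$ is supported in $\tau>0$. After discarding a part that tends to zero, it is supported in $\tau\geq R_j$, where $R_j\to\infty$. Choose $\delta_j\to0$ so slowly that the decomposition
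\[
F_j=F_j^0+F_j',\qquad \widehat F_j^0=1_{\{\nu\leq\delta_j\tau\}}\widehat F_j,
\]
satisfies
\begin{equation}\label{slow}
\lim_{\delta\to0}\limsup_{j\to\infty}\big\|1_{\{\nu\leq\delta\tau\}}\widehat F_j'\big\|=0.
\end{equation}
We put $G_j=e^{-i\pi\nu/2}F_j^0$, and denote by $u_j^0$ and $u_j'$ the waves that correspond to $F_j^0$ and $F_j'$. A multiplier $c(-D_y/D_t)$ multiplies all the measures by $|c(\zeta)|^2$. Hence we may assume that $\zeta=-\eta/\tau$ stays in a compact subset of $(-1,1)$. Write $w=\kappa/\tau=(1-\zeta^2)^{1/2}$.

By \eqref{smoothing} and \eqref{slow},
\[
\limsup_{j\to\infty}\|u_j'\|^2_{L^2(r<\rho)}=o(\rho)\qquad\text{as }\rho\to0.
\]
A leg that ends or begins at $r=0$ spends at least the time $\rho$ in $\{r<\rho\}$. So these legs have measure zero for $u_j'$, and $\sigma_\pm$ are the same for $u_j^0$ as for $u_j$.

Let $r$ vary in a compact subset of $(0,\infty)$. By \eqref{hankel} and \eqref{bes2},
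\begin{equation}\label{inout}
\widehat U_j^0(r)=w^{-1/2}\Big(e^{-i\pi/4}e^{i\kappa r}e^{i\psi}\widehat G_j+e^{i\pi/4}e^{-i\kappa r}e^{-i\psi}e^{i\pi\nu}\widehat G_j\Big)+o(1)
\end{equation}
in $L^2$, where $\psi=\kappa r\,h(\nu/\kappa r)$. On the support of $\widehat G_j$, the phase $\psi$ agrees with
\[
\psi_j=\delta_j^2\,\tau\,g_j\Big(\frac{\nu}{\delta_j\tau},\zeta,r\Big),
\]
where the functions $g_j$ are bounded in $C^\infty$ and have a fixed compact support in their first two variables. We set $\psi_j=0$ for $\tau\leq0$.

For fixed $(\tau,\eta)$, Lemma \ref{lem:comm} gives $\|[\psi_j,a]\|\lesssim\delta_j$. For fixed $\nu$, the function $\psi_j$ is Lipschitz in $(\tau,\eta)$ with constant $O(\delta_j^2)$, whence $\|[\psi_j,b]\|\lesssim\delta_j^2$. Thus the unitary operators $e^{\pm i\psi_j}$ commute with the operators in \eqref{density} up to errors that tend to zero, and they do not change limit densities. The multipliers $e^{\pm i\kappa r}$ move limit densities by the maps $T_{\mp r}$, where
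\[
T_r(t,y,\zeta,\theta)=(t+r/w,\ y+r\zeta/w,\ \zeta,\ \theta).
\]
Finally, regard the two terms in \eqref{inout} as functions of $(t,y,r)$ with values in a Hilbert space. Since $\p_r\psi_j=O(\delta_j^2\tau)$, they are microlocalized where the variable dual to $r$ equals $\kappa$ and $-\kappa$, respectively. So their cross term vanishes in the limit. If $\tilde\sigma_-$ and $\tilde\sigma_+$ are the limit densities of $G_j$ and $e^{i\pi\nu}G_j$, then the limit density of $u_j^0$ in $r>0$ is
\begin{equation}\label{radial}
w^{-1}\big((T_{-r})_*\tilde\sigma_-+(T_r)_*\tilde\sigma_+\big)\,dr.
\end{equation}

On the other hand, $\nu\leq\delta_j\tau$ implies that the angular gradient of $\p_t^{-1}u_j^0$ tends to zero. Hence almost all legs of $u_j^0$ have constant $\theta$. This holds trivially for the legs in the edges of $C(Y)$. By Proposition \ref{prop:legs}, the density \eqref{radial} is therefore also given by the same formula with $\sigma_\pm$ in place of $\tilde\sigma_\pm$. It follows that
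\[
(T_{-2r})_*(\sigma_--\tilde\sigma_-)=\tilde\sigma_+-\sigma_+\qquad\text{for almost all }r>0.
\]
All four measures are finite, since the energy on the model is bounded. Letting $r\to\infty$ gives $\sigma_+=\tilde\sigma_+$, and then $\sigma_-=\tilde\sigma_-$.
\end{proof}

\section{Geometric Rays in the Support}\label{sec:rays}

The operator $e^{i\pi\nu}$ is in general not local, and this is the source of diffraction. The next lemma passes from its behaviour at high frequency to a statement about all functions.

\begin{lem}\label{lem:unc}
Suppose that the link $\cY$ has the following property.
\begin{enumerate}
\item[(H)] If $f_j$ is orthonormal in $L^2(\cY)$, $|f_j|^2d\theta\rightharpoonup m_-$ and $|e^{i\pi\nu}f_j|^2d\theta\rightharpoonup m_+$, then $\supp m_-\times\supp m_+$ meets $\cR$.
\end{enumerate}
Then $\supp\phi\times\supp e^{i\pi\nu}\phi$ meets $\cR$ for every nonzero $\phi\in L^2(\cY)$.
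\end{lem}

\begin{proof}
If $\phi$ is a finite sum of eigenfunctions, then so is $e^{i\pi\nu}\phi$. Both are analytic on the connected regular part of $\cY$, so both have full support, and the claim is clear.

Otherwise, let $\varepsilon>0$. The functions $s\mapsto\cos(s\lambda)$ with distinct $\lambda\geq0$ are linearly independent on $(-\varepsilon,\varepsilon)$. Hence the functions $\cos(s\nu)\phi$, $|s|<\varepsilon$, span an infinite dimensional space. Choose an orthonormal sequence $f_j$ in it. By finite speed of propagation on $\cY$, each $f_j$ is supported within distance $\varepsilon$ of $\supp\phi$. As $\cos(s\nu)$ commutes with $e^{i\pi\nu}$, the function $e^{i\pi\nu}f_j$ is supported within distance $\varepsilon$ of $\supp e^{i\pi\nu}\phi$. Now apply (H), let $\varepsilon\to0$, and recall that $\cR$ is closed.
\end{proof}

\subsection{Edges}

Denote by $R_{\pm\pi}$ the push forward by $\theta\mapsto\theta\pm\pi$. On the positive Fourier modes of $\bS$, and on the negative ones, $e^{i\pi\nu}$ is one of these two translations. An orthonormal sequence tends weakly to zero, so the cross terms between its positive and negative parts vanish in the limit. Thus $m_-=m^1+m^2$ and $m_+=R_\pi m^1+R_{-\pi}m^2$ with $m^1,m^2\geq0$, and the circle has the property (H).

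\begin{prop}\label{prop:edge}
At an open edge there are decompositions into nonnegative measures
\[
\sigma_-=\sigma_-^{\rm f}+\sigma^1+\sigma^2,\qquad
\sigma_+=\sigma_+^{\rm f}+R_\pi\sigma^1+R_{-\pi}\sigma^2,\qquad
\sigma^{\rm f}_\pm=\sigma^z_\pm(d\theta)\,\rho(dz).
\]
Here $\rho$ is a locally finite measure, and $\sigma_\pm^z$ are absolutely continuous probability measures on $\bS$ such that $\supp\sigma_-^z\times\supp\sigma_+^z$ meets $\cR$.
\end{prop}

We call $\sigma_\pm^{\rm f}$ the \emph{focused} parts.

\begin{proof}
The claim is local in $z$. Expand the functions $G_j$ of Proposition \ref{prop:passage} in the orthonormal Fourier basis of $L^2(\bS)$, with coefficients $G_{j,k}(t,y)$, $k\in\Z$. We may assume that $\|G_{j,k}\|$ converges for each $k$. Choose $N_j\to\infty$ so slowly that
\begin{equation}\label{tight}
\lim_{N\to\infty}\limsup_{j\to\infty}\sum_{N<|k|\leq2N_j}\|G_{j,k}\|^2=0.
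\end{equation}
Up to an error that tends to zero, $G_j$ is the sum of its parts with $|k|\leq N_j$, with $k>2N_j$, and with $k<-2N_j$. If $a$ in \eqref{density} is a trigonometric polynomial, then these parts give orthogonal contributions for large $j$. So their limit densities add up, and the same holds for $e^{i\pi\nu}G_j$. On the last two parts $e^{i\pi\nu}$ is a translation by $\pm\pi$, and their densities are $\sigma^1$ and $\sigma^2$.

Polarizing \eqref{density} for the pairs $(G_{j,k},G_{j,l})$ gives a positive semidefinite matrix of measures $\rho_{kl}(dz)$. Its trace $\rho$ is a finite measure, and $\rho_{kl}=\varrho_{kl}(z)\rho$, where $\varrho(z)$ is a positive operator on $L^2(\bS)$ of trace one. Write $\varrho(z)=\sum_n\phi_n^z\otimes\overline{\phi_n^z}$ with $\phi_1^z\neq0$. By \eqref{tight}, the first part of $G_j$ and its image under $e^{i\pi\nu}$ have the limit densities $\sigma_\mp^z(d\theta)\rho(dz)$, where
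\[
\sigma_-^z=\sum_n|\phi_n^z|^2\,d\theta,\qquad \sigma_+^z=\sum_n|e^{i\pi\nu}\phi_n^z|^2\,d\theta.
\]
Lemma \ref{lem:unc}, applied to $\phi_1^z$, gives the geometric pair.
\end{proof}

We use this proposition to join legs into rays. Let a leg that ends at $(z,\theta)$ pass to its two successors with the probabilities $d\sigma^1/d\sigma_-$ and $d\sigma^2/d\sigma_-$, and let it be killed with the remaining probability $d\sigma_-^{\rm f}/d\sigma_-$. This defines a sub-Markov kernel $Q$ on the legs that end on open edges, and
\begin{equation}\label{kernel}
\Pi Q\leq\Pi.
\end{equation}
Start the associated Markov chain from a law that is absolutely continuous with respect to $\Pi$. By \eqref{kernel}, the same absolute continuity holds at each step. Almost surely, therefore, all legs of the chain have their graphs in $\supp m$. If the chain is not killed and does not reach a vertex, then it forms a geometric ray that exists for all later times, by Lemma \ref{lem:geom}(ii). There is a similar chain that runs backward in time.

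\subsection{Vertices}\label{sec:vertices}

Write $m^{\rm c}$ for the part without atoms of a measure $m$. A coupling of two measures is a measure on the product space that has them as its marginals.

\begin{prop}\label{prop:link}
Let $f_j$ be bounded in $L^2(Y;\cH)$, and suppose that $|f_j|^2d\theta\rightharpoonup m_-$ and $|e^{i\pi\nu}f_j|^2d\theta\rightharpoonup m_+$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] there is a coupling of $m_-$ and $m_+$ that is carried by $\cR$;
\item[(b)] the set $\supp m_-^{\rm c}\times\supp m_+^{\rm c}$ meets $\cR$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a wave on the cone.} Suppose first that $\nu^{-1}f_j\to0$. On $\cU=\{|t|<r\}\subset\R\times C(Y)$, define
\[
\beta=\sqrt{r^2-t^2},\qquad s=\arccos(-t/r),\qquad v_j=r^{-1/2}e^{is\nu}\nu^{-1}f_j.
\]
We have $\p_ts=1/\beta$ and $\p_rs=-t/(r\beta)$. Consequently,
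\[
(\p_ts)^2-(\p_rs)^2=r^{-2},\qquad \p_t^2s=\p_r^2s+r^{-1}\p_rs.
\]
Since $r^{1/2}\Box r^{-1/2}=\p_t^2-\p_r^2-r^{-1}\p_r+r^{-2}\nu^2$, it follows that $\Box v_j=0$. Thus $v_j$ is a wave sequence in $\cU$, a set that contains no vertex. For fixed $t$,
\begin{equation}\label{shell}
|\p_tv_j|^2\,r^2dr\,d\theta=|e^{is\nu}f_j|^2\,\frac{d\beta}{\beta}\,d\theta.
\end{equation}

Moreover, $(t\p_t+r\p_r)v_j=-v_j/2\to0$. Hence the defect measure is carried by the set where $r\dot r=t$. The same holds for the limit densities on the edges, because the part of $r\p_r$ that is transverse to an edge vanishes on that edge. On a leg in an edge this relation would force $|t|=r$, so these legs have measure zero. On almost every other leg $\beta$ is a positive constant. Such a leg never leaves $\cU$, and its successors have the same $\beta$.

We restrict $\Pi$ to the legs with $1<\beta<e$. Let $\lambda_t$ be the distribution of $\theta\in Y$ at time $t$ under this measure. On these legs, $s\to0$ uniformly as $t\to-\infty$, and $s\to\pi$ uniformly as $t\to\infty$. By Proposition \ref{prop:legs}, \eqref{shell} and Lemma \ref{lem:comm}, we have, for $t$ outside a null set,
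\begin{equation}\label{limits}
\lambda_t(Y)=m_-(Y),\qquad \lambda_t\rightharpoonup m_\pm\quad\text{as }t\to\pm\infty.
\end{equation}

\emph{Step 2: no focusing.} Suppose that the focused parts vanish on the legs under consideration. Start the chain from $\Pi$ restricted to the legs that exist at a time $t_0$. It is never killed. By \eqref{kernel} and induction, the sum of the laws of its successive legs is at most $\Pi$, because all legs but the first begin after $t_0$. For almost every $t_1>t_0$, its angular distribution at time $t_1$ is therefore at most $\lambda_{t_1}$. Equality holds, since the total masses agree.

We obtain a coupling of $\lambda_{t_0}$ and $\lambda_{t_1}$. By Lemma \ref{lem:geom}(iii), it is carried by pairs that are joined by geometric arcs, and the lengths of these arcs tend uniformly to $\pi$ as $t_0\to-\infty$ and $t_1\to\infty$. A weak limit of these couplings gives (a).

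\emph{Step 3: focusing.} Suppose instead that the focused part at some edge does not vanish. Fix $z$, and consider the legs that begin at $(z,\theta)$, $\theta\in\bS$. Unfold them to half lines in $\R^3$ by reflections in the faces. Their directions lie on a circular cone around the edge. All unfolded edges lie on countably many lines through the vertex. The half line can meet one of the other lines only if it lies in the plane spanned by that line and the edge, and this plane contains just two directions of the cone. Hence, apart from countably many $\theta$, the leg has no end. It then has a limiting direction $\Theta_+(z,\theta)\in Y$. The map $\theta\mapsto\Theta_+(z,\theta)$ is countable-to-one, because the limiting velocity is the image of the initial velocity under an element of a countable group.

Since $\sigma_+^z$ has no atoms, neither has the push forward of $\sigma_+^{\rm f}$ by $\Theta_+$. By \eqref{limits}, this push forward is at most $m_+$. So $\Theta_+(z,\theta)\in\supp m_+^{\rm c}$ for $\rho$-almost every $z$ and $\sigma_+^z$-almost every $\theta$. In the same way, the incoming legs have limiting directions $\Theta_-(z,\theta)\in\supp m_-^{\rm c}$.

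Fix a $z$ for which both statements hold, and a geometric pair $(\theta_-,\theta_+)$ in $\supp\sigma_-^z\times\supp\sigma_+^z$. Approximate $\theta_\pm$ by angles for which the statements hold. The corresponding legs project to arcs in $Y$ that issue from a cone point. The lengths of the incoming and the outgoing arcs depend only on $z$, and they add up to $\pi$. By Lemma \ref{lem:geom}(i), the arcs converge to two geometric arcs with the initial directions $\theta_\pm$. These form one geometric arc of length $\pi$, with its end points in $\supp m_\mp^{\rm c}$. This gives (b).

\emph{Step 4: the general case.} If $f_j$ is orthonormal in $L^2(Y)$, then $\nu^{-1}f_j\to0$ and $m_\pm\neq0$. So Steps 1--3 show that $Y$ has the property (H).

Suppose now that $\nu^{-1}f_j$ does not tend to zero. Then the coefficient $h_j\in\cH$ of $f_j$ with respect to some fixed eigenfunction stays away from zero along a subsequence. The scalar functions $\langle f_j,h_j/|h_j|\rangle_\cH$ have a weak limit $\phi\neq0$. By weak lower semicontinuity,
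\[
m_-\geq|\phi|^2\,d\theta,\qquad m_+\geq|e^{i\pi\nu}\phi|^2\,d\theta.
\]
Hence (b) follows from Lemma \ref{lem:unc}.
\end{proof}

\subsection{Construction of the ray}

We return to a wave sequence on $\R\times X$. Let $\cP_+$ be the set of beginnings $(z,\theta)$ of geometric rays that exist for all later times and have their graphs in $\supp m$. Let $\cP_-$ be the corresponding set of ends, for the past. At each open edge and at each vertex these sets are closed. This follows from Lemma \ref{lem:geom}(i), since $\theta$ stays constant for a locally uniform time after a beginning and before an end. To prove Theorem \ref{thm:ray}, it is enough to find
\begin{equation}\label{goal}
(z,\theta_-)\in\cP_-,\qquad(z,\theta_+)\in\cP_+,\qquad(\theta_-,\theta_+)\in\cR.
\end{equation}

Let $\Gamma$ be the countable group generated by the reflections in the planes of the faces of $\Omega$. Let $\mathcal V$ be the orbit under $\Gamma$ of the vertices, and $\mathcal E$ the orbit of the lines that contain the edges. Consider a geometric ray that leaves a point $p\in\Sigma$. Until it meets a vertex, its projection to $\overline\Omega$ is mapped, piecewise by elements of $\Gamma$, onto the open half line from $p$ in its initial direction. This is so for both choices of the successor at each edge.

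We call the initial direction \emph{generic} if this half line contains no point of $\mathcal V$, does not lie in a line of $\mathcal E$, and meets no line of $\mathcal E$ at a right angle. For each fixed $p$, all but countably many directions are generic. The next lemma expresses that energy cannot be focused twice, and it is here that the dimension matters.

\begin{lem}\label{lem:generic}
At each open edge and each vertex, $\sigma_\pm$-almost every $(z,\theta)$ with a generic direction belongs to $\cP_\pm$.
\end{lem}

\begin{proof}
By time reversal it suffices to treat $\sigma_+$. Call a leg \emph{tame} if it begins on $\Sigma$ and ends on an open edge with $\zeta\neq0$. We claim that the tame legs have measure zero for the focused parts $\sigma_-^{\rm f}$.

Fix $z$ with $\zeta\neq0$, and unfold backward the legs that end at $(z,\theta)$, $\theta\in\bS$. Their directions lie on a circular cone that is not contained in a plane. Only finitely many half lines of this cone meet a given point or a given line, away from the apex. Thus only countably many of these legs begin on $\Sigma$. Since $\sigma_-^z$ has no atoms, the claim follows.

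Consequently, $Q$ has total mass one at $\Pi$-almost every tame leg. Start the chain from the legs that begin with a generic direction. Each of its legs is either tame or has no end. So, almost surely, the chain is never killed and never reaches a vertex. It forms a geometric ray in $\supp m$ that exists for all later times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ray}]
We distinguish three cases.

\emph{Case 1: the focused part at some edge is nonzero.} The measures $\sigma_\pm^z$ have no atoms, so they are carried by generic directions. By Lemma \ref{lem:generic}, and since $\cP_\pm$ are closed, we have $\{z\}\times\supp\sigma_\pm^z\subset\cP_\pm$ for $\rho$-almost every $z$. Proposition \ref{prop:edge} now gives \eqref{goal}.

To describe the other cases, fix a vertex, and let $b(t)$ be a test function with small support. Let $m_\pm^b$ be the marginal in $\theta$ of $|b|^2\sigma_\pm$. With $G_j$ as in Proposition \ref{prop:passage}, regard $f_j=bG_j$ as a function on $Y$ with values in $L^2(\R;\mathbb C^2)$. Then Proposition \ref{prop:link} applies to the pair $m_-^b$, $m_+^b$.

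\emph{Case 2: at some vertex, {\rm (b)} holds for a sequence $b_k$ whose supports shrink to a point $t_*$.} The measure $(m_\pm^{b_k})^{\rm c}$ is carried by generic directions. By Lemma \ref{lem:generic}, it is carried by the closed set of those $\theta$ for which $(t,\theta)\in\cP_\pm$ with some $t\in\supp b_k$. Hence there are $(t_\pm^k,\theta_\pm^k)\in\cP_\pm$ with $t_\pm^k\to t_*$ and $(\theta_-^k,\theta_+^k)\in\cR$. Passing to a limit gives \eqref{goal}.

\emph{Case 3: neither of the above.} At each vertex, every time has a neighbourhood such that (a) holds for all $b$ supported in it. Given $\varepsilon>0$, choose a locally finite partition of unity $\sum_ib_i^2=1$ by such functions, with supports of length at most $\varepsilon$. Combine the coupling for each $b_i$ with the conditional distributions of $t$ given $\theta$, and sum over $i$. This gives a coupling of $\sigma_-$ and $\sigma_+$ that is carried by the set where $|t_--t_+|\leq\varepsilon$ and $(\theta_-,\theta_+)\in\cR$. A weak limit as $\varepsilon\to0$ is a coupling of $\sigma_-$ and $\sigma_+$ under which the second leg is a successor of the first.

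By disintegrating this coupling, we extend $Q$ to the legs that end at vertices, and \eqref{kernel} remains true. As there are no focused parts at the edges, the chain is never killed, and neither is the backward chain. Since $m\neq0$, we have $\Pi\neq0$. Run both chains from a leg whose law is absolutely continuous with respect to $\Pi$. By Lemma \ref{lem:geom}(ii), they almost surely form a complete geometric ray with its graph in $\supp m$.
\end{proof}

\section{Further Results}

\subsection{Convergence of the finite element method}

Let $\Omega$ be a convex polyhedron, and consider quasi uniform meshes of size $h$ that are fitted to $\Omega$ and $\omega$. Let $\tilde u_h$ be the solution of the stabilized scheme of \cite{BFO}, with a time step comparable to $h$, interpolated linearly in time. In the proof of \cite[Theorem 4.6]{BFO} it is shown, without any use of geometric control, that
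\begin{equation}\label{residual}
\|u-\tilde u_h\|_{L^2(\cO)}+\|\Box(u-\tilde u_h)\|_{H^{-1}(\M)}\lesssim h\|u\|_{H^3(\M)}.
\end{equation}
This part of their analysis carries over to convex polyhedra, where the Dirichlet problem has $H^2$ regularity; see \cite[Section 5.2]{BFO}. Combining \eqref{residual} with Theorem \ref{thm:stab} removes the need for an exhaustion by smooth domains.

\begin{cor}
If $\cO$ satisfies the geometric control condition and $u\in H^3(\M)$ solves \eqref{pf}, then
\[
\sup_{t\in[0,T]}\|u(t)-\tilde u_h(t)\|_{L^2(\Omega)}\lesssim h\|u\|_{H^3(\M)}.
\]
\end{cor}

By the usual duality, Theorem \ref{thm:obs} also gives exact controllability in $H_0^1(\Omega)\times L^2(\Omega)$, in time $T$ and with controls in $L^2(\cO)$, on every polyhedron.

\subsection{Necessity of the condition}\label{sec:nec}

Call a billiard trajectory \emph{ordinary} if it misses the edges and reflects transversally from the faces. Suppose that a uniform limit of ordinary trajectories misses $\overline\omega$ for $t\in[0,T]$. Then some ordinary trajectory does so too, and a Gaussian beam along it \cite{R} shows that \eqref{obs} fails. Thus, up to the difference between $\omega$ and $\overline\omega$, our condition is necessary for every geometric ray that is such a limit.

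A ray with one or two junctions, located on open edges, is such a limit. Indeed, its unfolding can be displaced independently at two different times, so that it passes each edge on the prescribed side. With more junctions the prescribed sides can be incompatible, for instance at three parallel and coplanar unfolded edges. Theorem \ref{thm:obs} requires these rays to meet $\omega$ as well, and we do not know whether this is needed.

\subsection{A trapped diffracted ray}\label{sec:example}

Let $\Omega$ be a regular tetrahedron, and let $K$ be the segment that joins the midpoints of two opposite edges. It is perpendicular to both edges and bisects their dihedral angles $\alpha=\arccos(1/3)$. Put
\[
\omega_\varepsilon=\{x\in\overline\Omega:\dis(x,K)>\varepsilon\}.
\]
The diffracted ray that runs back and forth along $K$ never meets $\omega_\varepsilon$. The $\Gamma$-condition fails too, since every face contains an end point of $K$.

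Nevertheless, if $T$ exceeds the length of $K$, then \eqref{obs} holds with $\omega=\omega_\varepsilon$ for all small $\varepsilon$. Otherwise, Theorem \ref{thm:obs} and Lemma \ref{lem:geom}(i) would give a geometric ray whose projection stays in $K$ for $t\in(0,T)$. This ray would have to turn back at an edge, which requires $\alpha/2\pm\pi$ to be congruent to $\alpha/2$ or $-\alpha/2$ modulo $2\alpha$. That is impossible, because $2<\pi/\alpha<3$.

\end{document}
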